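\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\QED}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\Proof}[1]{\noindent{\bf Proof#1:}\;}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\pd}{\partial}
\newcommand{\rd}{{\rm d}}
\newcommand{\dvol}{\,{\rm dvol}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\II}{{\rm II}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}

\begin{document}

\title{Energy identities in all dimensions for harmonic maps\\ and their heat flow with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the energy lost by a sequence of stationary harmonic maps with free boundary is exactly that of harmonic spheres and discs: the defect measure is rectifiable of codimension two, and its density is almost everywhere a finite sum of bubble energies. The same holds at almost every time for sequences of smooth harmonic map heat flows, with or without boundary. The dimension, the metric, the closed target and the closed submanifold that carries the boundary values are arbitrary. Both results follow from one principle, whose main ingredient is a Pohozaev inequality along Lipschitz graphs.
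\end{abstract}

\section{Energy identities}
\label{sec identity}

In the critical dimension of a nonlinear elliptic equation, solutions of bounded energy can only blow up where a definite quantum of energy concentrates. Wehrheim \cite{W} derived this from a general mean value inequality that allows for nonlinear boundary conditions. Her principle bounds the lost energy from below, but does not say where it goes. The first aim of this paper is to account for all of it, for harmonic maps with a free boundary condition and for their heat flow, in every dimension above the critical one. The second aim is to isolate three properties from which such an identity follows. For stationary maps away from the boundary the identity is a theorem of Naber and Valtorta \cite{NV}. For the flow without boundary, Lin and Wang \cite{LW2,LW3} proved it when the target is a round sphere.

Throughout, $D$ is a smooth Riemannian manifold of dimension $n=m+2\geq3$. It may be noncompact and may have boundary. We fix closed smooth submanifolds $K\subset N\subset\R^q$, let $\II$ be the second fundamental form of $N$, and let $\Delta$ be the trace of the Hessian. The boundary value problem for maps into $N$ is
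\begin{equation}\label{bvp}
\left\{\begin{array}{ll}
\pd_t u=\Delta u-\II(u)(\nabla u,\nabla u) &\text{in } D,\\
u\in K,\quad \pd_\nu u\perp T_uK &\text{on }\pd D.
\end{array}\right.
\end{equation}
A map $u\in W^{1,2}(D,N)$ is called {\em stationary} if it is a time independent weak solution of (\ref{bvp}), and if the energy $E(u)=\int|\nabla u|^2$ is also critical under the flows of all compactly supported vector fields tangent to $\pd D$.

A {\em bubble} is a nonconstant smooth harmonic sphere in $N$, or a nonconstant smooth harmonic disc with the boundary condition in (\ref{bvp}). We view it as a map $v$ on the plane or half plane. It {\em arises at $x$} from a sequence $u_k$ if there are a subsequence, points $x_k\to x$ and scales $r_k\to0$ such that, in suitable coordinates $(y,z)\in\R^m\times\R^2$, the maps $u_k(x_k+r_k(y,z))$ converge to $v(z)$ in $C^1_{\rm loc}$ away from finitely many planes $\R^m\times\{z_j\}$.

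\begin{thm}\label{thm main}
{\rm(i)} Let $u_k$ be stationary maps of bounded energy such that $u_k\to u$ weakly in $W^{1,2}_{\rm loc}$ and $|\nabla u_k|^2\dvol\to\mu$ as Radon measures on $D$. Then
$$
\mu=|\nabla u|^2\dvol+\theta\,\cH^{n-2}|_\Sigma
$$
for a countably $(n-2)$-rectifiable set $\Sigma\subset D$. For $\cH^{n-2}$-almost every $x\in\Sigma$ there are finitely many bubbles $v_1,\ldots,v_l$ arising at $x$, all of them spheres if $x\notin\pd D$, such that
$$
\theta(x)=E(v_1)+\dots+E(v_l).
$$
{\rm(ii)} Let $u_k:D\times(0,t_*)\to N$ be smooth solutions of (\ref{bvp}) with $\sup_{k,t}E(u_k(t))<\infty$. After passing to a subsequence, $u_k(t)$ and $|\nabla u_k(t)|^2\dvol$ converge weakly for every $t$, and the conclusion of {\rm(i)} holds for the sequence $u_k(t)$ at almost every $t$.
\end{thm}

We now state the principle behind this theorem. Let $U\subset\R^n$ be a ball with a Lipschitz metric $g$, and let $H$ be either empty or the hyperplane $\{x_n=0\}$. In the second case all data are assumed to be invariant under the reflection in $H$. This case comes from extending a map evenly across $\pd D$. Balls are always Euclidean. To $u\in W^{1,2}(U,N)$ we associate
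$$
e=|\nabla u|_g^2\sqrt{\det g},\qquad \mu=e\,\rd x,\qquad
T^i_j=e\,\delta^i_j-2\sqrt{\det g}\;g^{il}\la\pd_lu,\pd_ju\ra .
$$

\begin{dfn}\label{dfn adm}
The map $u$ is {\em $\Lambda$-admissible with error} $h\in L^2(U)$, $h\geq0$, if $\Lambda^{-1}\leq g\leq\Lambda$ and the following hold.
\begin{itemize}
\item[\rm(A1)] $\mu(B_r(x))\leq\Lambda r^m$ whenever $B_r(x)\subset U$.
\item[\rm(A2)] $\bigl|\int\tr(T\,DX)\bigr|\leq\int|X|\,h\,|\nabla u|$ for all Lipschitz vector fields $X$ with compact support in $U$.
\item[\rm(A3)] Suppose $B_r(x)\subset U$ and $r^{-m}\mu(B_r(x))+r^{1-m}\int_{B_r(x)}h^2\leq\Lambda^{-1}$. Then on $B_{r/\Lambda}(x)$ the map $u$ is Lipschitz, is $C^2$ up to $H$ from either side, and satisfies $r|\nabla u|+r^2|\nabla^2u|\leq\Lambda$. Moreover $|\Delta_gu-\II(u)(\nabla u,\nabla u)|\leq h$ off $H$, and the boundary condition in (\ref{bvp}) holds on $H$.
\end{itemize}
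\end{dfn}

We call $u$ {\em regular} at the points of the balls $B_{r/\Lambda}(x)$ in (A3). For $r\leq1$ the rescaled map $u(x+r\,\cdot)$ is again $\Lambda$-admissible, with metric $g(x+r\,\cdot)$ and error $r^{3/2}h(x+r\,\cdot)$. Here we either take $x\in H$, or restrict to a ball disjoint from $H$ and then forget $H$.

\begin{thm}\label{thm principle}
Let $u_k$ be $\Lambda$-admissible for fixed $U,g,H$, with errors bounded in $L^2$. Suppose that $u_k\to u$ weakly and $\mu_k\to\mu$. Then $\mu=|\nabla u|_g^2\dvol+\theta\cH^m|_\Sigma$ with $\Sigma$ countably $m$-rectifiable. At almost every $x\in\Sigma\setminus H$, the density $\theta(x)$ is a finite sum of energies of spheres arising at $x$. At almost every $x\in\Sigma\cap H$, it is twice a finite sum of energies of spheres and discs arising at $x$.
\end{thm}

\Proof{}
Pass to a subsequence such that $T_k\to T_\infty$ and $h_k^2\,\rd x\to\sigma$ as measures. Let $\Sigma$ be the set where $\mu$ has positive upper $m$-density. It has Lebesgue measure zero. The set where $r^{1-m}\sigma(B_r(x))$ does not tend to zero is $\cH^m$-null, and hence $\mu$-null by (A1). Near any point outside these two sets, (A3) gives $C^1$-convergence on either side of $H$. So $\mu=|\nabla u|_g^2\dvol+\mu|_\Sigma$.

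We have $T_\infty=(1-2S)\mu$, where $S(x)$ is $g$-self-adjoint, nonnegative and of trace one. Thus $1-2S$ has rank at least $m$, and if the rank is $m$ then $S$ vanishes on its range. By (A2) the divergence of $T_\infty$ is a measure. We use the following theorem \cite[Prop.~3.1]{ADHR}, which goes back to \cite{AS}. Suppose that the divergence of a matrix valued measure is a measure, and that its polar has rank at least $m$ almost everywhere. Then its restriction to the set of positive upper $m$-density is $m$-rectifiable, and there the range of the polar is the approximate tangent plane. It follows that $\mu|_\Sigma=\theta\cH^m|_\Sigma$ with $\Sigma$ rectifiable, and that $S=0$ on $T_x\Sigma$ almost everywhere.

At almost every $x\in\Sigma$ the measure $\mu$ has the tangent measure $\theta(x)\cH^m|_{T_x\Sigma}$, the matrix $S$ is approximately continuous, and $r^{1-m}\sigma(B_r(x))\to0$. We may also assume $T_x\Sigma\subset H$ if $x\in H$. Choose linear coordinates, compatible with the reflection if $x\in H$, in which $g(x)$ is Euclidean and $T_x\Sigma=\R^m\times\{0\}$. This only changes $\Lambda$. If $r_k\to0$ slowly enough, then $u_k(x+r_k\,\cdot)$ is a flat sequence of density $\theta(x)$ in the sense of section~\ref{sec neck}.

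It remains to decompose the density $\theta$ of a flat sequence. By theorem~\ref{thm scale} and lemma~\ref{lem cyl}, a further rescaling has a limit with
$$
\theta=\int_{\R^2}|\nabla v|^2+\sum_j\theta_j,\qquad \theta_0\leq\theta_j\leq\theta-\hbar .
$$
Here $\theta_0,\hbar>0$ are fixed, $v$ is constant or a bubble, and $\theta_j$ is the mass of an atom at $z_j\in\R^2$. If $H\neq\emptyset$, then $v$ is the even extension of a disc, and the atoms off $H$ come in mirror pairs. Rescaling slowly about $(0,z_j)$ gives a flat sequence of density $\theta_j$, with $H=\emptyset$ if that point is not on $H$. Induction on $\lfloor\theta/\hbar\rfloor$ finishes the proof.
\QED

In section~\ref{sec mean} we show that stationary maps and time slices of flows are admissible, and deduce theorem~\ref{thm main}. We first compare it with what was known.

For {\bf stationary harmonic maps} in the interior, Lin \cite{L} proved that the defect measure is rectifiable. The identity is due to Lin and Rivi\`ere \cite{LR} for sphere targets and to Naber and Valtorta \cite{NV} in general. This case of theorem~\ref{thm main} is therefore not new. From \cite{NV} we take the idea of measuring radial energy from curved approximations to the concentration set, one at each scale. There these are best approximating submanifolds constructed from the map. Here they are the mollifications of a single Lipschitz graph, and their curvature is controlled by a Littlewood--Paley estimate, as in \cite{Do}. The resulting inequality, lemma~\ref{lem radial}, uses only (A1) and (A2). This is why it tolerates both a boundary and a time derivative.

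For {\bf free boundary conditions} on surfaces the identity is known by work of Laurain and Petrides \cite{LP} and of Jost, Liu and Zhu \cite{JLZ}. In higher dimensions Scheven \cite{Sch} proved partial regularity. We know of no earlier identity at the boundary for $n\geq3$ and general $N,K$.

For the {\bf heat flow} on surfaces see Ding and Tian \cite{DT}. For $n\geq3$, Lin and Wang \cite{LW2,LW3} proved rectifiability for all targets, and the identity for round spheres. To our knowledge theorem~\ref{thm main}(ii) is new for general $N$ even if $\pd D=\emptyset$. Defect measures and bubbles for approximations of a free boundary flow were recently studied by Das, Hyder and Sire \cite{DHS}. We do not treat Ginzburg--Landau approximations or weak flows.

For {\bf half-harmonic maps} into $K\subset\R^q$, the harmonic extension of a bounded stationary map is a stationary solution of (\ref{bvp}) with target $\R^q$; see Millot and Sire \cite{MS}. A bounded part of $\R^q$ embeds isometrically in a flat torus, so theorem~\ref{thm main} applies, and all bubbles are discs. This extends the identity of Da Lio \cite{DL}, for maps from a line into spheres, to all dimensions and targets. If $K$ is a unit sphere, the discs are branched covers of flat discs \cite{FS}, so $\theta$ is an integer multiple of $2\pi$.

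\section{Neck estimates}
\label{sec neck}

In this section we show that no energy is lost between the scale of a concentration set and the scale of its first bubble. We write $x=(y,z)\in\R^m\times\R^2$ and
$$
\Theta(x,r)=\frac{\mu(B_r(x))}{\omega_mr^m},
$$
where $\omega_m$ is the volume of the unit ball in $\R^m$. Constants depend only on $n,N,K,\Lambda$ and on fixed cutoff functions. The symbol $o(1)$ stands for a quantity that tends to zero as $k\to\infty$, uniformly in all other variables. We often omit the index $k$.

Let $u_k$ be $\Lambda$-admissible on balls about $0$ whose radii tend to infinity, all with the same $H$. We call the sequence {\em cylindrical} if $\Lip(g_k)\to0$, if $g_k$ converges locally uniformly to the Euclidean metric, and if
$$
|\nabla_yu_k|^2+h_k^2\to0\qquad\text{in }L^1_{\rm loc}(\R^n).
$$
It is {\em flat of density} $\theta>0$ if in addition $\mu_k\to\theta\,\rd y\otimes\delta_0$.

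\begin{lem}\label{lem cyl}
Every cylindrical sequence has a subsequence with
$$
\mu_k\to\rd y\otimes\lambda,\qquad \lambda=|\nabla v|^2\rd z+\sum_j\theta_j\delta_{z_j}.
$$
The sum is finite and $\theta_j\geq\theta_0:=(2\Lambda\omega_m)^{-1}$. The map $v$ is constant or a bubble: a sphere if $H=\emptyset$, and the even extension of a disc otherwise. Away from the planes $\R^m\times\{z_j\}$ we have $u_k\to v$ in $C^1_{\rm loc}$ on either side of $H$.

Moreover, for each $\eta>0$ there is $\hbar>0$, independent of the sequence, with the following property. If $x_k\to(y,z)$ and $\lambda(B_{1/4}(z))\leq\hbar$, then for large $k$ the map $u_k$ is regular at $x_k$ and $|\nabla u_k(x_k)|\leq\eta$.
\end{lem}

\Proof{}
Testing (A2) with vector fields in the $y$-directions shows that any limit of $\mu_k$ is invariant under translations in $y$. So it is of the form $\rd y\otimes\lambda$, and
\begin{equation}\label{limit density}
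\lim_k\Theta_k((y,z),r)=\int\bigl(1-r^{-2}|z'-z|^2\bigr)_+^{m/2}\,\rd\lambda(z')
\end{equation}
locally uniformly in $(y,z)$. By (A1) the measure $\lambda$ is finite. Away from its atoms of mass at least $\theta_0$, property (A3) gives $C^1$-convergence of a subsequence. The limit is a harmonic map $v(z)$ of finite energy that satisfies the boundary condition on $H$. Its isolated singularities, including the one at infinity, are removable by \cite{SU} in the interior and by \cite{F,JLZ} at the boundary. The last claim follows from (A3) on $B_{1/8}(x_k)$, by interpolating between the $L^2$-norm of $\nabla u_k$ and the bound on $\nabla^2u_k$.
\QED

In particular, every flat sequence has density $\theta\geq\theta_0$. The main result of this section is the following.

\begin{thm}\label{thm scale}
There is $\hbar>0$ such that every flat sequence of density $\theta$ has a subsequence with the following property. There are bounded points $x_k$, lying in $H$ if $H\neq\emptyset$, and scales $r_k\to0$ such that $u_k(x_k+r_k\,\cdot)$ is cylindrical, and its limit $\lambda$ has total mass $\theta$ and no atom of mass greater than $\theta-\hbar$.
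\end{thm}

The proof consists in surrounding the concentration set by a region of the following kind.

\begin{prp}\label{prp neck}
There is $\eta_0>0$ such that the following holds for every flat sequence. Let $c_k:\R^m\to\R^2$ be supported in $B_4$, with graph in $H$ if $H\neq\emptyset$. Let $R_k:\R^m\to(0,\infty)$ and $L_k\to\infty$ satisfy
$$
\Lip(c_k)+L_k\Lip(R_k)+L_k\sup_{B_1}R_k\to0 .
$$
Put $d=|z-c_k(y)|$. Suppose that $u_k$ is regular with $d\,|\nabla u_k|\leq\eta_0$ on the set $\{|y|\leq1,\ R_k(y)\leq d\leq1\}$. Then for every nonnegative $\chi\in C_c^\infty(B_1^m)$
$$
\int_{\{L_kR_k\leq d\leq1\}}\chi(y)\,\rd\mu_k\to0 .
$$
\end{prp}

We prove this in two lemmas, under the hypotheses of the proposition. Fix a smooth nonincreasing function $\psi$ with $\psi=1$ on $(-\infty,\frac12]$ and $\psi=0$ on $[1,\infty)$. Define
$$
w(y,s)=\chi(y)\,\psi(2s)\Bigl(1-\psi\Bigl(\frac{\log(s/R(y))}{\log L}\Bigr)\Bigr),\qquad \zeta(x)=w(y,d).
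$$
Then $w$ vanishes unless $R(y)\leq s\leq\frac12$, and it equals $\chi(y)$ for $LR(y)\leq s\leq\frac14$. Its derivatives satisfy
\begin{equation}\label{weight}
|\nabla_yw|\leq C+C\,\frac{\Lip(R)}{R(y)}\,{\bf 1}_{\{s\leq LR(y)\}},\qquad
s\bigl(|\pd_sw|+|\nabla_yw|\bigr)\leq Cs+o(1).
\end{equation}
All integrals below are over $\{|y|\leq1,\ d\leq1\}$. There the total energy is bounded, and since $c_k\to0$ and the sequence is flat,
\begin{equation}\label{concentrate}
\int d^{1/2}\,\rd\mu=o(1).
\end{equation}
In each plane $\{y\}\times\R^2$ we use polar coordinates $(r,\phi)$ about $c(y)$, so that $r=d$.

\begin{lem}[Pohozaev inequality]\label{lem radial}
$\displaystyle\ \int\zeta\bigl(2|\pd_ru|^2-|\nabla u|^2\bigr)\leq o(1)$.
\end{lem}

\Proof{}
Put $\ell=\Lip(c)=o(1)$. Let $c_s$ be the mollification of $c$ at scale $s$ by an even kernel supported in the unit ball. Then $|c_s-c|\leq\ell s$ and $|\nabla c_s|\leq\ell$. Define
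$$
\beta(y,s)=s|\nabla^2c_s(y)|+|\pd_sc_s(y)|,\qquad \beta^*(y,s)=\sup_{|y'-y|\leq s}\beta(y',s).
$$
The functions $s\nabla^2c_s$ and $\pd_sc_s$ are convolutions of $\nabla c$ with smooth kernels of mean zero at scale $s$. So are their images under $s^j\nabla_y^j$. The Sobolev embedding on balls of radius $2s$ and Plancherel's theorem therefore give
$$
\int_0^\infty\!\!\int_{\R^m}\beta^*(y,s)^2\,\rd y\,\frac{\rd s}s\leq C\int|\nabla c|^2\leq C\ell^2 .
$$
By (A1), the set $\{|y-y'|<s,\ d\leq2s\}$ has $\mu$-measure at most $Cs^m$. Bound $\beta(y,s)^2$ by the average of $\beta^*(\cdot,s)^2$ over $B_s(y)$ and apply Fubini's theorem. This gives
\begin{equation}\label{square}
\int\!\!\int_{d/2}^1\beta(y,s)^2\,\frac{\rd s}s\,\rd\mu\leq C\ell^2 .
\end{equation}

Put $\xi_s(x)=(0,z-c_s(y))$. Then $|\xi_s|\leq d+\ell s$ and $|\pd_s\xi_s|\leq\beta$. Integration by parts and Young's inequality give Hardy's inequality in the form
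$$
\int_{d/2}^1\frac{|\xi_s|^2}{s^2}\,\frac{\rd s}s\leq\frac{4|\xi_{d/2}|^2}{d^2}+\int_{d/2}^1|\pd_s\xi_s|^2\,\frac{\rd s}s .
$$
Together with (\ref{square}) this implies
\begin{equation}\label{hardy}
\int\!\!\int_{d/2}^1\frac{|\xi_s|^2}{s^2}\,\frac{\rd s}s\,\rd\mu\leq C .
\end{equation}

Let $V_s(y)\subset\R^n$ be the graph of the linear map $\nabla c_s(y)$. Let $\Pi_s(x)$ be the $g(x)$-orthogonal projection with kernel $V_s(y)$. We test (A2) with
$$
X(x)=\int_0^\infty w(y,s)\,\psi_s(x)\,\Pi_s(x)\xi_s(x)\,\frac{\rd s}s,\qquad \psi_s=\psi(|\xi_s|/s).
$$
This field has compact support, and it is Lipschitz because $R$ has a positive minimum on $B_1$. Where $\psi_s\neq0$ we have $|\xi_s|\leq s$ and $d\leq2s$. Hence $|X|\leq C$, and (A2) gives $\int\tr(T\,DX)=o(1)$.

For a vector $p=(p_y,p_z)$ we have $D\xi_s(p)=p-(p_y,\nabla c_s\,p_y)$. The last vector lies in $V_s$, so $\Pi_sD\xi_s=\Pi_s$. Thus $DX$ is the integral with respect to $\rd s/s$ of
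$$
w\psi_s\Pi_s\;+\;w\psi_s(D\Pi_s)\xi_s\;+\;\psi_s\,\Pi_s\xi_s\otimes\nabla_yw\;+\;w\,\Pi_s\xi_s\otimes\nabla\psi_s .
$$
We estimate the contributions of these four terms to $\int\tr(T\,DX)$.

The first term may be unbounded after integration in $s$, but it has a sign. Since $\Pi_s$ is a $g$-orthogonal projection of rank two,
$$
\tr(T\,\Pi_s)=2\sqrt{\det g}\;\bigl|\rd u|_{V_s}\bigr|_g^2\geq0 .
$$

In the second term we have $|D\Pi_s|\leq C(\beta/s+\Lip(g))$. By the Cauchy--Schwarz inequality, (\ref{square}) and (\ref{hardy}), its contribution is at most $C\ell+C\Lip(g)=o(1)$ in absolute value.

For the third term we use the first bound in (\ref{weight}). At each point
\begin{align*}
\int_0^\infty\psi_s|\xi_s||\nabla_yw|\,\frac{\rd s}s
&\leq C\int_{d/2}^1(d+\ell s)\,\frac{\rd s}s+C\,\frac{\Lip(R)}{R}\int_0^{LR}\rd s\\
&\leq C\bigl(d^{1/2}+\ell+L\,\Lip(R)\bigr).
\end{align*}
So its contribution is $o(1)$ by (\ref{concentrate}).

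The fourth term is supported where $s/4\leq d\leq2s$, and there it is bounded. On this set we replace $g$ by the Euclidean metric, $\Pi_s$ by the projection onto $\R^2$, $c_s$ by $c$, $\nabla c_s$ by $0$, and $w(y,s)$ by $w(y,d)$. By (\ref{weight}) this changes its pairing with $T$ by at most $(Cd+o(1))|\nabla u|^2$. The interval $d/2\leq s\leq4d$ has bounded measure for $\rd s/s$, so the total error is $o(1)$. What remains is
$$
\int\zeta\bigl(|\nabla u|^2-2|\pd_ru|^2\bigr)\int_0^\infty\frac ds\,\psi'\Bigl(\frac ds\Bigr)\frac{\rd s}s\;\rd x
=\int\zeta\bigl(2|\pd_ru|^2-|\nabla u|^2\bigr).
$$
The four contributions add up to $o(1)$, and the first is nonnegative. This proves the lemma.
\QED

The angular energy is estimated by comparing $u$ with its circular means, as in \cite{SU,DT}. At the boundary we first project the means to $K$.

\begin{lem}\label{lem angular}
If $\eta_0$ is small, then $\displaystyle\int\zeta\,r^{-2}|\pd_\phi u|^2\leq C\eta_0\int\zeta|\nabla u|^2+o(1)$.
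\end{lem}

\Proof{}
On the support of $\zeta$, the oscillation of $u$ over each circle $\{y,r={\rm const}\}$ is at most $2\pi\eta_0$. If $H=\emptyset$, let $\bar u(y,r)$ be the mean of $u$ over this circle. If $H\neq\emptyset$, the circle meets $H$, where $u\in K$. We then let $\bar u$ be the nearest point projection of the mean to $K$. The differential of this projection at the mean has norm at most $1+C\eta_0$. In both cases, on each circle,
\begin{gather}
|u-\bar u|^2\leq C\int|\pd_\phi u|^2\rd\phi\leq C\eta_0^2,\qquad
\int|\nabla\bar u|^2\rd\phi\leq C\int|\nabla u|^2\rd\phi,\label{circle}\\
\int\la\pd_ru,\pd_ru-\pd_r\bar u\ra\,\rd\phi\geq-C\eta_0\int|\pd_ru|^2\rd\phi .\label{jensen}
\end{gather}
Multiply the equation in (A3) by $\zeta(u-\bar u)$ and integrate by parts on each side of $H$. On $H$, both $u$ and $\bar u$ lie in $K$ and $\pd_\nu u\perp T_uK$. Hence $|\la\pd_\nu u,u-\bar u\ra|\leq C|\nabla u||u-\bar u|^2$ there, and we obtain
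$$
\int\la\nabla u,\nabla(\zeta(u-\bar u))\ra_g\dvol\leq C\int\zeta\bigl(|\nabla u|^2+h\bigr)|u-\bar u|+C\int_H\zeta|\nabla u||u-\bar u|^2 .
$$
The measure on $H$ is $\rd y\,\rd r$, and $|\nabla u|\leq\eta_0/r$. So by (\ref{circle}) the right hand side is at most $C\eta_0\int\zeta|\nabla u|^2+o(1)$.

On the left, the term containing $\nabla\zeta$ is $o(1)$. This follows from $r|\nabla\zeta|\leq Cr+o(1)$, the Cauchy--Schwarz inequality on circles, (\ref{circle}) and (\ref{concentrate}). In the other term we may replace $g$ by the Euclidean metric and drop the $y$-derivatives at a cost of $o(1)$, because $\nabla_yu\to0$ in $L^2$. This leaves
$$
\int\zeta\bigl(r^{-2}|\pd_\phi u|^2+\la\pd_ru,\pd_ru-\pd_r\bar u\ra\bigr).
$$
Since $\zeta$ is constant on circles, (\ref{jensen}) completes the proof.
\QED

\Proof{ of proposition \ref{prp neck}}
We have the identity
$$
|\nabla u|^2=\bigl(2|\pd_ru|^2-|\nabla u|^2\bigr)+2r^{-2}|\pd_\phi u|^2+2|\nabla_yu|^2 .
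$$
So the two lemmas give $\int\zeta|\nabla u|^2\leq C\eta_0\int\zeta|\nabla u|^2+o(1)$. For small $\eta_0$ this implies $\int\zeta\,\rd\mu\to0$. The region $\frac14\leq d\leq1$ carries energy $o(1)$ by (\ref{concentrate}).
\QED

\Proof{ of theorem \ref{thm scale}}
Fix $\eta\leq\eta_0/2$ so small that $|\nabla u|\leq\eta/r$ on $B_r(x)$ forces $\Theta(x,r)<\theta_0/2$ for any $\Lambda$-admissible map. Take $\hbar\leq\theta_0/4$ as in lemma~\ref{lem cyl} for this $\eta$. We proceed in four steps.

\medskip\noindent{\em Step 1: Good slices and their scales.}
The integral of $|\nabla_yu_k|^2+h_k^2$ over $|z|<3$ tends to zero in $L^1(B_3^m)$. By the maximal inequality there are Borel sets $G=G_k\subset B_1^m$ with $|B_1^m\setminus G|\to0$ such that
\begin{equation}\label{good}
r^{-m}\int_{B_r(y,z)}\bigl(|\nabla_yu|^2+h^2\bigr)=o(1)\qquad\text{for } y\in G,\ |z|\leq1,\ r\leq1 .
\end{equation}
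Let $x=(y,z)$ be such a point, and use linear coordinates in which $g(x)$ is Euclidean. Testing (A2) with radial vector fields gives
$$
\frac{\rd}{\rd r}\Theta(x,r)\geq-C\Lip(g)\,\Theta(x,r)-Cr^{-m}\int_{B_r(x)}h|\nabla u|\geq-o(1),
$$
by (A1) and (\ref{good}). The change of coordinates distorts radii by a factor $1+o(1)$. Using (\ref{limit density}) at radius $1$, we obtain in the original coordinates
\begin{equation}\label{mono}
\Theta(x,r)\leq\Theta(x,r')+o(1)\leq\theta+o(1)\qquad\text{for }0<r\leq r'\leq1 .
\end{equation}
Call $z$ a {\em centre} if $|z|\leq1$ and, in case $H\neq\emptyset$, also $(0,z)\in H$. By (\ref{good}) and (\ref{mono}), rescaling with $r_k\to0$ about points $(y_k,z_k)$, where $y_k\in G_k$ and $z_k$ is a centre, gives a cylindrical sequence whose limits satisfy $\lambda(\R^2)\leq\theta$.

For $y\in G$ define
$$
\rho(y)=\inf\bigl\{r\in(0,1]\;\big|\;\Theta((y,z),r)>\theta-\hbar\text{ for some centre }z\bigr\}.
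$$
Flatness implies $\sup_G\rho\to0$. If $\rho(y)=0$, then by (\ref{mono}) and compactness some point above $y$ has positive upper $m$-density for $\mu_k$. As $e_k\in L^1$, these points form an $\cH^m$-null set. So after removing from $G_k$ a set of measure $o(1)$, we may assume $\inf_{G_k}\rho>0$ for each $k$. Choose measurably a centre $z(y)$ such that $x(y)=(y,z(y))$ satisfies $\Theta(x(y),r)>\theta-\hbar$ for some $r<2\rho(y)$. Then
\begin{equation}\label{pinch}
\Theta(x(y),r)\geq\theta-\hbar-o(1)\qquad\text{for }2\rho(y)\leq r\leq1 .
\end{equation}
In particular $\sup_G|z(y)|\to0$.

\medskip\noindent{\em Step 2: The neck.}
Fix $A\geq1$. We claim that for large $k$ and all $y'\in G$, the map $u$ is regular and satisfies
\begin{equation}\label{cone}
|\nabla u(y,z)|\leq\frac{\eta}{|z-z(y')|}\qquad\text{whenever}\quad 4\rho(y')+\frac{|y-y'|}A\leq|z-z(y')|\leq2 .
\end{equation}
Otherwise take a sequence of counterexamples and put $s_k=|z_k-z(y_k')|$. Since $\nabla u_k\to0$ locally uniformly off $\R^m\times\{0\}$, we must have $s_k\to0$. Rescale by $s_k$ about $x(y_k')$. The limit has $\lambda(\R^2)\leq\theta$, and $\lambda(B_{1/2})\geq\theta-\hbar$ by (\ref{pinch}) and (\ref{limit density}). The rescaled counterexamples satisfy $|z|=1$ and $|y|\leq A$. This contradicts the last part of lemma~\ref{lem cyl}.

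From now on let $A=A_k\to\infty$ so slowly that (\ref{cone}) holds and $A\sup_G\rho\to0$. Then for $y,y'\in G$
\begin{equation}\label{lip}
\delta:=|z(y)-z(y')|\leq8\rho(y)+8\rho(y')+2|y-y'|/A .
\end{equation}
Indeed, if this failed, (\ref{cone}) would give $|\nabla u|\leq4\eta/(3\delta)$ on $B_{\delta/4}(x(y))$. Then $\Theta(x(y),\delta/4)<\theta_0/2$ by the choice of $\eta$, which contradicts (\ref{pinch}).

For $y\in\R^m$ and $\alpha=1,2$ define
\begin{align*}
c^\alpha(y)&=\inf_{y'\in G}\bigl(z^\alpha(y')+8\rho(y')+2|y-y'|/A\bigr),\\
R(y)&=100\inf_{y'\in G}\bigl(\rho(y')+|y-y'|/A\bigr),
\end{align*}
except that we set $c^2=0$ if $H\neq\emptyset$. Then $R>0$, $\Lip(c)\leq3/A$ and $\Lip(R)\leq100/A$. By (\ref{lip}),
\begin{equation}\label{close}
|c(y)-z(y')|\leq12\bigl(\rho(y')+|y-y'|/A\bigr)\qquad\text{for all }y\in\R^m,\ y'\in G .
\end{equation}
Given $y$, choose $y'\in G$ with $\rho(y')+|y-y'|/A\leq R(y)/50$. Then $|c(y)-z(y')|\leq R(y)/4$. So (\ref{cone}) shows that $u$ is regular with $d\,|\nabla u|\leq2\eta\leq\eta_0$ wherever $R(y)\leq d\leq1$.

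By (\ref{close}) we have $c\to0$ uniformly on $B_4$. So we can cut $c$ off outside $B_3$ and still have $\Lip(c)=o(1)$. Proposition~\ref{prp neck} now applies with $L=A^{1/4}$. Fix a nonnegative $\chi\in C_c^\infty(B_1^m)$ with $\int\chi=1$. We conclude that
\begin{equation}\label{core}
\int\chi f\,\rd y\to\theta,\qquad\text{where}\quad f(y)=\int_{\{d<LR(y)\}}e(y,z)\,\rd z .
\end{equation}

\medskip\noindent{\em Step 3: Most slices keep their energy.}
Put $b=A^{1/2}R$. On $B_2$ both $b$ and $\Lip(b)$ are $o(1)$. Let $\bar f(y)$ be the average of $f$ over $B_{b(y)}(y)$. For $y\in B_2$ we have
$$
\int_{\{|y-y'|<b(y')\}}\frac{\chi(y')}{\omega_mb(y')^m}\,\rd y'=\chi(y)+o(1).
$$
So Fubini's theorem and (\ref{core}) give $\int\chi\bar f\to\theta$.

For $y\in B_1$, the part of $\{d<LR\}$ above $B_{b(y)}(y)$ lies in the ball about $(y,c(y))$ of radius $(1+o(1))b(y)$. Hence
$$
\bar f(y)\leq\Theta\bigl((y,c(y)),(1+o(1))b(y)\bigr)+o(1)\leq C .
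$$
If $y\in G$, then $b(y)\leq100A^{1/2}\rho(y)$ and $|c(y)-z(y)|\leq12\rho(y)$. We use (\ref{mono}) to increase the radius to $A\rho(y)$, then move the centre to $x(y)$, and use (\ref{mono}) again. This gives
$$
\bar f(y)\leq\Theta(x(y),2A\rho(y))+o(1)\leq\theta+o(1).
$$
Since $|B_1\setminus G|\to0$, it follows that $I_k(2A_k)\to0$, where
$$
I_k(M)=\int_{G_k}\chi(y)\bigl(\theta-\Theta_k(x(y),M\rho(y))\bigr)_+\,\rd y .
$$
This holds along any subsequence, for every $A_k\to\infty$ that is slow enough for Step~2. The functions $I_k$ do not depend on that choice. By a diagonal argument, therefore,
$$
\lim_{M\to\infty}\limsup_{k\to\infty}I_k(M)=0 .
$$

\medskip\noindent{\em Step 4: The choice of $x_k$ and $r_k$.}
Choose $M_j$ with $\limsup_kI_k(M_j)<4^{-j}$. For each $J$ and all large $k$ there is then a point $y\in G_k$ with
$$
\sum_{j=1}^J2^j\bigl(\theta-\Theta_k(x(y),M_j\rho(y))\bigr)_+\leq2 .
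$$
Letting $J\to\infty$ slowly with $k$, we obtain points $y_k$. Put $x_k=x(y_k)$ and $r_k=\rho(y_k)$. By Step~1 the rescaled sequence is cylindrical, and a subsequence has a limit with $\lambda(\R^2)\leq\theta$. By (\ref{limit density}) we also have $\lambda(\R^2)\geq\theta-2^{1-j}$ for every $j$. So $\lambda(\R^2)=\theta$.

Let $z_*$ be an atom of $\lambda$. If $H=\emptyset$ or $(0,z_*)\in H$, then $z(y_k)+r_kz_*$ is a centre for large $k$. The definition of $\rho$ gives $\Theta(x_k+r_k(0,z_*),r_k/2)\leq\theta-\hbar$, and hence $\lambda(\{z_*\})\leq\theta-\hbar$. In the remaining case the mirror image of $z_*$ is another atom of the same mass, so $\lambda(\{z_*\})\leq\theta/2\leq\theta-\hbar$.
\QED

\section{Mean value inequalities}
\label{sec mean}

It remains to verify admissibility. This is essentially known; compare \cite{St,CS} in the interior and \cite{CL,Sch} at the boundary. We include the argument because (A3) is a statement about a single time slice. Near a point of $\pd D$ we use Fermi coordinates, and extend the metric and the map evenly across $H=\{x_n=0\}$. The extended metric is Lipschitz.

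\begin{thm}\label{thm mean}
For each $p\in D$ and $E_0,t_0>0$ there are a coordinate ball $U$ about $p$ and constants $\Lambda,C$ with the following properties. Every stationary map of energy at most $E_0$ is $\Lambda$-admissible on $U$ with error $h=C|\nabla u|$. If $u$ is a smooth solution of (\ref{bvp}) with $\sup_tE(u(t))\leq E_0$, then for $3t_0<t<t_*$ the map $u(t)$ is $\Lambda$-admissible on $U$ with error given by
$$
h^2=C\Bigl(|\nabla u(t)|^2+|\pd_tu(t)|^2+\int_0^{t_0}s^{-1/2}|\pd_tu(t-s)|^2\,\rd s\Bigr).
$$
\end{thm}

\Proof{}
Take $U$ relatively compact in a chart, with radius less than $\min(1,\sqrt{t_0})$. We regard stationary maps as static solutions, and write $\mu_t$ for the energy measure at time $t$. For Lipschitz $X$ and $\varphi$ of compact support in the chart,
\begin{align}
\int\tr(T\,\nabla X)\,\rd x&=2\int\la\pd_tu,\pd_Xu\ra\dvol,\label{stat}\\
\frac{\rd}{\rd t}\int\varphi\,\rd\mu_t&=-2\int\bigl(\varphi|\pd_tu|^2+\la\pd_tu,\pd_{\nabla\varphi}u\ra\bigr)\dvol .\label{energy}
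\end{align}
Here $\nabla X$ is the covariant derivative. The reflection creates no terms on $H$. In (\ref{stat}), only the part of $X$ that is equivariant under the reflection contributes. This part is tangent to $H$, and for such fields (\ref{stat}) follows from stationarity or from the boundary condition. In (\ref{energy}) we use $\la\pd_tu,\pd_\nu u\ra=0$. The Christoffel symbols are bounded, so (\ref{stat}) gives (A2).

Next, let $\varphi\geq0$ be smooth and depend on time. Take $X=\nabla\varphi$ in (\ref{stat}) and complete the square in (\ref{energy}). This gives
$$
\frac{\rd}{\rd t}\int\varphi\,\rd\mu_t\leq\int(\pd_t\varphi+\Delta\varphi)\,\rd\mu_t-2\int\Bigl(\nabla^2\varphi-\frac{\nabla\varphi\otimes\nabla\varphi}{\varphi}\Bigr)(\nabla u,\nabla u)\dvol .
$$
Use linear coordinates about a given point in which the metric at that point is Euclidean. Let $\varphi$ be $s^{-m/2}\exp(-|x|^2/4s)$, with $s=t_1-t$, times the square of a cutoff function. For the Euclidean metric the integrand on the right vanishes where the cutoff equals one. For a Lipschitz metric it is at most $C(|x|/s+|x|^3/s^2)\varphi\,e$ there. For bounded $s$, the factor in front of $e$ is at most $Cs^{-4/5}\varphi$ on $|x|\leq s^{2/5}$ and is bounded elsewhere. The terms from the cutoff are bounded multiples of $e$ as well. Gronwall's inequality, applied after rescaling $r$ to $1$, yields Struwe's estimate
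\begin{equation}\label{struwe}
\varrho^{-m}\mu_t(B_\varrho(x))\leq Cr^{-m}\sup_{t-r^2\leq t'\leq t}\mu_{t'}(B_r(x))\qquad\text{for }\varrho\le r .
\end{equation}
This proves (A1), uniformly for all times greater than $2t_0$.

Now suppose that the quantity in (A3) is at most $\delta\leq1$ at time $t$. By the definition of $h$,
$$
\int_{t-r^2}^t\int_{B_r(x)}|\pd_tu|^2\leq Cr\int_{B_r(x)}h^2\leq C\delta r^m .
$$
Then (\ref{energy}) with a cutoff function, (A1) and the Cauchy--Schwarz inequality give $\mu_{t'}(B_{r/2}(x))\leq C\sqrt\delta\,r^m$ for $t-r^2\leq t'\leq t$. By (\ref{struwe}) it follows that
\begin{equation}\label{small}
\varrho^{-m}\mu_{t'}(B_\varrho(x'))\leq C\sqrt\delta
\end{equation}
for all $(x',t')\in Q=B_{r/4}(x)\times[t-r^2/2,t]$ and $\varrho\leq r/4$. A stationary map is smooth near any point where its scaled energy is sufficiently small. This is Bethuel's theorem \cite{B} in the interior and Scheven's theorem \cite{Sch} at a free boundary. So for small $\delta$, in both of our cases $u$ is smooth on $Q$ up to $H$.

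In Fermi coordinates of $N$ about $K$, the boundary condition in (\ref{bvp}) is a Dirichlet condition for the normal components and a Neumann condition for the tangential ones. The equation is a diagonal heat equation whose right hand side is quadratic in $\nabla u$. So by the parabolic $L^p$ and Schauder estimates, a bound on $\nabla u$ in a backward cylinder implies a bound on $\nabla^2u$ in a smaller one.

We finish with the Heinz trick, as in \cite{W}. On a slightly smaller closed cylinder in $Q$, maximize the product of $|\nabla u|$ and the parabolic distance to the parabolic boundary. If this maximum is large, rescale by $|\nabla u|^{-1}$ about the maximum point. This gives a solution on a backward unit cylinder with $|\nabla u|\leq2$, and with $|\nabla u|=1$ at the top centre. Its second derivatives are bounded near that point, so its energy there is bounded below. For small $\delta$ this contradicts (\ref{small}). Hence $r|\nabla u|+r^2|\nabla^2u|\leq C$ on $B_{r/16}(x)$ at time $t$, which proves (A3).
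\QED

\Proof{ of theorem \ref{thm main}}
Part (i) follows from theorems~\ref{thm mean} and~\ref{thm principle} on a countable cover of $D$. The reflection doubles the part of the limit measure that lies on $\pd D$, which accounts for the factor two in theorem~\ref{thm principle}.

For (ii), identity (\ref{energy}) shows that $\pd_tu_k$ is bounded in $L^2$ on compact subsets of $D\times(0,t_*)$. It also shows that the functions $t\mapsto\int\varphi\,\rd\mu_{k,t}$ have locally uniformly bounded variation. By the theorems of Arzel\`a--Ascoli and Helly, a subsequence has $u_k(t)$ and $\mu_{k,t}$ convergent for every $t$.

Fix $U$ and $t_0$ as in theorem~\ref{thm mean}. By Fubini's theorem, the functions $t\mapsto\int_Uh_k^2$ are bounded in $L^1_{\rm loc}(3t_0,t_*)$. By Fatou's lemma, for almost every $t$ there is a further subsequence along which $\int_Uh_k^2$ is bounded. Theorem~\ref{thm principle} applies to it, and passing to it does not change the limits. Letting $t_0\to0$ along a sequence and using countable covers of $D$ completes the proof.
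\QED

\end{document}
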